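\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{noitemsep,topsep=2pt}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sB}{\mathsf{b}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

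\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{A critical elliptic stochastic PDE and the random-field $\phi^4$ model at the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the elliptic stochastic PDE with white noise and defocusing cubic non-linearity at the critical order $\sigma=d/3$, $d\leq5$, of the fractional Laplacian. The equation is regularized by a lattice and by a temperature that vanishes with the lattice spacing. This turns it into the long-range random-field $\phi^4$ model at its upper critical dimension. For a small coupling constant independent of the cutoff we construct a critical point and prove that the continuum limit solves a linear equation. We determine the logarithmic corrections to the mass counterterm, the equation of state and the finite-size scaling.
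\end{abstract}

\tableofcontents

\section{Introduction}

Duch~\cite{duch} used the flow equation to solve elliptic SPDEs with cubic non-linearity for all sub-critical orders $\sigma>d/3$ of the fractional Laplacian. The subject of the present paper is the critical equation
\begin{equation}\label{eq:spde}
 (-\Delta)^{\sigma/2}\varPhi=\xi-\lambda\varPhi^3+\infty\varPhi,
 \qquad \sigma=d/3,\quad d\in\{1,\ldots,5\}.
\end{equation}
Here $\xi$ is the white noise on $\bR^d$ and $\lambda>0$ is small but does not depend on the UV cutoff. The equation is scale invariant and needs renormalization at every order of perturbation theory. It is the Euler--Lagrange equation of a ferromagnet in a random magnetic field~\cite{ps}, and $d=3\sigma$ is the upper critical dimension of this model.

The mass counterterm makes the energy non-convex, so a regularization must also select among solutions. We do this with a Gibbs measure. Let
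\[
 Af(x):=c_\sigma\sum_{y\in\bZ^d\setminus\{x\}}\frac{f(x)-f(y)}{|x-y|^{d+\sigma}},
\]
where $c_\sigma>0$ is such that the symbol of $A$ is $\hat A(p)=|p|^\sigma+O(|p|^2)$. Functions on $\bT=(\bZ/N\bZ)^d$ are identified with periodic functions on $\bZ^d$. From now on $\xi(x)$ are independent standard Gaussian variables. The Gibbs measure of the random-field $\phi^4$ model on $\bT$ has density proportional to
\begin{equation}\label{eq:gibbs}
 \exp\Big(-\sum_{x\in\bT}\Big(\frac12\phi A\phi+\frac\nu2\phi^2+\frac\lambda4\phi^4-(\xi+H)\phi\Big)(x)\Big).
\end{equation}
We write $\sP,\sE$ for thermal probabilities and expectations and $\bP,\bE$ for those over $\xi$. Laws of $\phi$ are averaged over $\xi$. For a Schwartz function $f$ set
\[
 \varPhi_r(f):=r^{\sigma/2-d}\sum_{x\in\bZ^d}f(x/r)\,\phi(x).
\]
In terms of $\varPhi_r$ the exponent in~\eqref{eq:gibbs} with $H=0$ is $-r^\sigma$ times the energy of Eq.~\eqref{eq:spde}, discretized with mesh $1/r$ and with counterterm $-r^\sigma\nu$. Thus $\lambda$ is unchanged and the temperature $r^{-\sigma}$ tends to zero. The following theorem is the main result.

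\begin{thm}\label{thm:main}
Let $d\in\{1,\ldots,5\}$, $\sigma=d/3$ and $b:=18\,|S^{d-1}|/(2\pi)^d$. For every sufficiently small $\lambda>0$ there exist $\nu_c\in\bR$ and $z,\theta>0$ with the following properties.
\begin{enumerate}
\item[(A)] Let $\sm\geq0$, $H=0$ and $\nu=\nu_c+\sm\,\theta^{-1}r^{-\sigma}(\log r)^{1/3}$. If $r\to\infty$ and $N\geq r^2$, then the finite-dimensional distributions of $\varPhi_r$ converge to those of
\[
 \sqrt z\,\big(\sm+(-\Delta)^{\sigma/2}\big)^{-1}\tilde\xi,
\]
where $\tilde\xi$ is a white noise on $\bR^d$. If $\sm>0$ and $N=r$, the same holds with a white noise of period one.
\item[(B)] Let $H=0$ and $\nu=\nu_c$. As $N\to\infty$,
\[
 \frac{N^{d/6}}{(\log N)^{1/3}}\,\frac1{N^d}\sum_{x\in\bT}\phi(x)
\]
converges in law to $b^{1/3}z^{1/2}$ times the real cube root of a standard Gaussian variable.
\item[(C)] Fix $C_*>0$. As $H\searrow0$, uniformly in $0\leq\nu-\nu_c\leq C_*H^{2/3}$ and $N\geq H^{-3}$,
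\[
 \bE\,\sE\,\phi(0)=(1+o(1))\Big(\frac2d\log\frac1H\Big)^{1/3}y,
 \qquad\text{where}\quad \theta(\nu-\nu_c)\,y+\frac{y^3}{bz}=H.
\]
In particular, at $\nu=\nu_c$ the magnetization is asymptotic to $\big(\frac{2bz}{d}H\log\frac1H\big)^{1/3}$.
\end{enumerate}
\end{thm}
\begin{proof}
Theorem~\ref{thm:uniform} controls the renormalization group flow at all scales and gives the asymptotics of the running parameters. From it we derive, in Theorem~\ref{thm:effective}, an elliptic equation for the coarse-grained field. Parts (A)--(C) are read off from this equation at the end of Sec.~\ref{sec:limit}.
\end{proof}

\begin{rem}
The upper critical dimension of random-field ferromagnets was predicted in~\cite{im,aim,grinstein}; see~\cite{bray,mg} for long-range couplings. The logarithmic exponents $1/3$ in Parts (A) and (C) are those of the pure $\phi^4_4$ model, as suggested by dimensional reduction~\cite{aim,ps}. For the pure model, Gaussian limits and logarithmic corrections are proved in~\cite{gk,bbs,adc}. The rigorous work on random fields has concentrated on the existence of a phase transition~\cite{bk,aw,cop,dhm}. The cube root of a Gaussian variable appears in the Curie--Weiss version of the model~\cite{ap}. We know of no earlier proof of a scaling limit, or of logarithmic corrections, for a random-field model at its upper critical dimension.
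\end{rem}

\begin{rem}
The theories of~\cite{hairer,kupiainen,duch} require sub-criticality. The critical elliptic equation treated in~\cite{gr,ds} is linear, and its coupling vanishes logarithmically with the cutoff. Ferdinand~\cite{ferdinand} constructs local solutions of the critical parabolic $\varPhi^4_4$ equation with focusing sign, vanishing bare coupling and many components. He asks whether his techniques give triviality for a fixed defocusing coupling. Part (A) is a triviality result at fixed coupling for the scalar elliptic problem. In this regime the regions where perturbation theory fails have positive density at every scale and cannot be excluded by restricting to a good event.
\end{rem}

\begin{rem}
The proof uses $\sigma<2$ and does not cover $d=6$, $\sigma=2$. It also uses the temperature, so we make no claim about exact minimizers of the lattice energy. We do not study large $\lambda$ or the phase $\nu<\nu_c$.
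\end{rem}

\section{Effective magnetization}

We decompose the interaction, rather than the Green function, into scales. This keeps all the intermediate models ferromagnetic.

\begin{dfn}
Fix a smooth radial function $q\geq0$ supported in $\{|x|<1/2\}$, with $q(0)>0$ and $\int q=1$, and let $q_s:=s^{-d}q(\cdot/s)$. For $x\in\bZ^d$ and $\ell\in[1,\infty]$ set
\[
 Q_s(x):=\frac{q_s(x)}{\sum_yq_s(y)},\qquad
 J_\ell(x):=c_q\int_1^\ell s^{-\sigma-1}(q_s\ast q_s)(x)\,\rd s.
\]
The constant $c_q$ is chosen so that $J_\infty(x)=c_\sigma|x|^{-d-\sigma}$ for $x\neq0$. Kernels are identified with convolution operators, and $|J_\ell|:=\sum_xJ_\ell(x)$. We put $A_\ell:=|J_\infty|-J_\ell$ and $a_\ell:=|J_\infty|-|J_\ell|$.
\end{dfn}

\begin{rem}
We have $A_\infty=A$. For $\ell\leq\ell'$ the kernel $J_{\ell'}-J_\ell$ is non-negative, positive semi-definite and has range $\ell'$. Since $\sigma<2$, the second moment of $J_\ell$ is $O(\ell^{2-\sigma})$. Hence, for $p\in[-\pi,\pi]^d$ and $|v|\leq1/\ell$,
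\begin{equation}\label{eq:symbol}
 a_\ell\asymp\ell^{-\sigma},\qquad
 \hat A_\ell(p)\asymp(\ell^{-1}+|p|)^\sigma,\qquad
 A_\ell\,e^{v\cdot x}=a_\ell\big(1+O(\ell^2|v|^2)\big)e^{v\cdot x}.
\end{equation}
Because $0\leq\hat A_\ell-\hat A\leq a_\ell$ and $3\sigma=d$, the following increasing function satisfies
\begin{equation}\label{eq:bubble}
 \sB(t):=18\int_{[-\pi,\pi]^d}\hat A_{e^t}(p)^{-3}\,\frac{\rd p}{(2\pi)^d}=bt+O(1).
\end{equation}
\end{rem}

\begin{dfn}
Let $D$ be a finite subset of $\bZ^d$ or of $\bT$. The measure $\sP^\tau_{\ell,D}[h]$ is obtained from~\eqref{eq:gibbs} by replacing $A$ by $A_\ell$ and $H$ by a function $h$, and by setting $\phi=\tau$ outside $D$. The logarithm of its partition function is $W^\tau_{\ell,D}[h]$. Its mean $M^\tau_{\ell,D}[h]$ is called the effective magnetization. We omit $\tau$ and $D$ if $D=\bT$. The parameter $\nu$ is regarded as one more component of the argument $h$, and $\rD$ denotes the derivative in both components. Adding a field to $h$ does not change $\nu$.
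\end{dfn}

The function $W$ is convex in the field, with gradient $M$. The measures increase stochastically with $\xi+h$ and with $\tau$, so they can be coupled monotonically~\cite{preston}.

\begin{lem}\label{lem:HS}
Let $D\subset\bT$, $\ell\leq\ell'\leq\infty$ and $I:=J_{\ell'}-J_\ell$. Let $\phi$ have law $\sP^\tau_{\ell',D}[h]$, and let $\eta:=I\phi+\vartheta$, where $\vartheta$ is an independent centered Gaussian field with covariance $I$. Given $\eta$, the law of $\phi$ is $\sP^\tau_{\ell,D}[h+\eta]$. Moreover, the law of $\eta$ is the one-time law of a stationary process solving
\begin{equation}\label{eq:langevin}
 \eta=\cI M^\tau_{\ell,D}[h+\eta]+\vartheta,\qquad
 (\cI f)(s):=\int_{-\infty}^se^{s'-s}If(s')\,\rd s'.
\end{equation}
Here $\vartheta$ is the stationary Ornstein--Uhlenbeck process with rate one and covariance $I$.
\end{lem}
\begin{proof}
With respect to the law of $\vartheta$, the density of $\eta$ given $\phi$ is $\exp(\la\eta,\phi\ra-\frac12\la\phi,I\phi\ra)$. Since $A_{\ell'}+I=A_\ell$, the first claim follows, and $\eta$ has density proportional to $\exp W^\tau_{\ell,D}[h+\eta]$. This law is invariant for $\rd\eta=(IM^\tau_{\ell,D}[h+\eta]-\eta)\,\rd s+\sqrt{2I}\,\rd B$, whose integrated form is~\eqref{eq:langevin}.
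\end{proof}

\begin{rem}
We will show that $M_\ell[h]$ is close to the solution of
\[
 (A_\ell+\mu)u+gu^3=h+\zeta,
\]
with a running mass $\mu$, a running coupling $g>0$ and an effective noise $\zeta$. We never expand in the non-linearity of this equation, which obeys the maximum principle. As a result the approximation survives on large deviations of the noise, and it fails with probability smaller than a large power of $1/\ell$. The remaining rare regions are treated as local perturbations of the measure in Sec.~\ref{sec:defects}.

Eq.~\eqref{eq:langevin} is a thermal analog of Kupiainen's recursion for the effective force~\cite{kupiainen}. The running parameters are computed from flow equations for cumulants, in the spirit of~\cite{duch}. A flow in the range of a positive kernel was used by Hutchcroft~\cite{hutchcroft} for percolation. Multi-scale treatments of rare regions of a random field go back to~\cite{fi,bk}.
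\end{rem}

\section{Scales and norms}

\begin{dfn}
Set $\ell_0:=1$ and $\ell_{k+1}:=L_k\ell_k$. Omitting the level $k$ from the notation, we define
\begin{gather*}
 \eps:=(\lambda^{-1}+b\log\ell)^{-1},\qquad
 \Lambda:=\eps^{-\alpha_1},\quad L:=\eps^{-\alpha_2},\quad\rho:=\eps^{-\alpha_3},\quad\Gamma:=\eps^{-2},\\
 \Omega:=\ell/\lambda,\quad\beta:=\ell^\sigma/\eps,\quad R:=\rho\ell\log^6\Omega,\quad\ft:=\exp(-\rho^2\log^2\Omega),\\
 \kappa:=\eps^{1/2}\Lambda^{-\sigma-1/20},\quad\bar\kappa:=\kappa\,(n_1\log\Omega)^{1/2},\quad
 \varsigma:=\eps\Lambda^{-1/40}+\eps^{1/2}\ell^{-1/10},\\
 \su:=\eps^{-1/2}\ell^{-\sigma/2},\quad\sh:=\eps^{-1/2}\ell^{-3\sigma/2},\quad\sn:=\rho^{-3}\ell^{-\sigma}(\lambda/\eps)^{1/3}.
\end{gather*}
\end{dfn}

\begin{rem}
The constants are chosen in this order. First $\alpha_1$, $\alpha_2/\alpha_1$ and $\alpha_3/\alpha_2$ are small, depending on $d$. Then the order of smoothness $n$ is large, then $n_1$ is large, and finally $\lambda$ is small. Exponents denoted by $C$ or $c$ depend only on $d$. Multiplicative constants, including those in $\lesssim$ and $O(\cdot)$, may depend on $\alpha_i,n,n_1$ but not on $\lambda,k,N$. Thus
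\[
 1\ll\rho^C\ll L,\quad L^C\ll\Lambda,\quad\Lambda^C\ll\eps^{-1}\leq\Omega,\quad\rho^{-n/20}\leq\eps^{100},\quad
 \Omega^{1/3}\leq\beta\leq\Omega^3.
\]
Since $\eps\log\Omega\lesssim1$, we also have $\bar\kappa\ll\Lambda^{-\sigma}$. A quantity is \emph{negligible} if it is smaller than any prescribed power of $1/\Omega$ once $\lambda$ is small. The sub-Gaussian norm is denoted by $\|\cdot\|_{\psi_2}$.
\end{rem}

\begin{dfn}
In \emph{units of level $k$} lengths are measured in $\ell$, spins in $\su$, fields in $\sh$, masses in $\ell^{-\sigma}$ and couplings in $\eps$. The sum $\ell^{-d}\sum_x$ is written as an integral and defines the pairing $\la\cdot,\cdot\ra$ and the $L^p$ norms. The symbols $\nabla^a$ are difference quotients, and $B(x,r)$ is the cube of center $x$ and radius $r$. In these units we set
\[
 \|h\|_{k,D}:=\max_{|a|\leq n}\sup_D|\nabla^ah|\ \vee\ |\nu-\nu_k|/\sn,\qquad
 |u|_{k,x}:=\sup_\varphi|\la\varphi,u\ra|.
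\]
The first norm uses only differences within $D$, and $D$ is omitted if $D=\bT$. The number $\nu_k$ is introduced in Sec.~\ref{sec:hyp}. For increments of $h$ we replace $\nu-\nu_k$ by the increment of $\nu$. The second supremum is over \emph{test functions} at $x$, that is, functions supported within distance $\ell$ of $x$ with $\|\varphi\|_k\leq1$.
\end{dfn}

\begin{rem}
In these units $\xi$ is a lattice white noise of variance $\eps$, the field $\vartheta$ has covariance $I/\beta$, and $\partial_sW[h+s\varphi]=\beta\la\varphi,M[h+s\varphi]\ra$. Up to bounded factors, the passage to level $k+1$ multiplies spins by $L^{\sigma/2}$ and fields by $L^{3\sigma/2}$, and it preserves the $L^2$ norm of a field.
\end{rem}

\begin{rem}
We often use the Landau--Kolmogorov inequality. For a function $F$ on a product of balls with radii at least $s$, and for fixed $j\leq l$,
\begin{equation}\label{eq:interp}
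 s^j\sup|\rD^jF|\lesssim\sup|F|+s^l\sup|\rD^lF|.
\end{equation}
In particular, a negligible function whose derivative of order $n+1$ is bounded by a power of $\Omega$ is negligible in $C^n$.
\end{rem}

\section{Elementary bounds for the Gibbs measures}

In this section $|\nu|\leq1$, and the volumes are bounded by a fixed power of $\Omega$.

\begin{lem}\label{lem:crude}
Suppose that $|\xi|+|h|\leq X$ on $D$ and $|\tau|\leq X$. Then for $x\in D$, even $p\geq4$ and any range of the interaction,
\[
 (\sE\,\phi(x)^p)^{1/p}\lesssim(p/\lambda)^{1/4}+(X/\lambda)^{1/3}+\lambda^{-1/2}.
\]
In particular, if $X\leq\Gamma^2$, then $\sP(|\phi(x)|>y)\leq e^{-y^2}$ for $y\geq\Gamma$.
\end{lem}
\begin{proof}
Let $m$ be the largest of these $L^p$ norms, attained at $x$. Integration by parts in $\phi(x)$ against $\phi(x)^{p-3}$ and the H\"older inequality give $\lambda m^4\lesssim p+Xm+m^2$. For the last claim take $p\approx y^2$.
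\end{proof}

\begin{rem}\label{rem:envelope}
Let $M^\pm_{\ell,D}$ correspond to $\tau=\pm\Gamma$. Assume $X\leq\Gamma^2$ in a domain $D'\supset D$. Assume also that $|\tau|\leq\Gamma$, or that $D$ is farther than $\ell$ from the complement of $D'$. Conditioning on the spins outside $D$ shows that on $D$, up to an error $\ft$, the function $M^\tau_{\ell,D'}$ is an average of the functions $M^{\tau'}_{\ell,D}$ with $|\tau'|\leq\Gamma$. Thus it lies between $M^-_{\ell,D}-\ft$ and $M^+_{\ell,D}+\ft$.

Derivatives of $W$ are cumulants. Hence derivatives of order $j$ are bounded by $(|D|\,\Omega)^{Cj}$. The same bound holds for their moments in $\xi$.
\end{rem}

\begin{lem}\label{lem:shell}
Write $\Delta_D:=M^+_{\ell,D}-M^-_{\ell,D}$. Let $D''\subset D'\subset D$, and let $\Sigma$ be the set of sites outside $D'$ within distance $\ell$ of $D'$. Assume that $\Sigma\subset D$, that $D''$ is farther than $\ell$ from $\Sigma$, and that $|\xi|+|h|\leq\Gamma^2$. Then for $x\in D''$,
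\[
 \Delta_D(x)\lesssim\ft+\Gamma\,(\Delta_{D''}(x)+\ft)\sum_{y\in\Sigma}\Delta_D(y).
\]
\end{lem}
\begin{proof}
Couple the two measures in $D$ so that $\phi^+\geq\phi^-$. Then $\Delta_D(x)$ is the mean of $M^{\phi^+}_{\ell,D'}(x)-M^{\phi^-}_{\ell,D'}(x)$. Up to an error $\ft$ we may assume $|\phi^\pm|\leq\Gamma$. Along the segment between these boundary conditions, the derivative is the covariance of $\phi(x)$ with
\[
 \sum_{y\in\Sigma,\,y'\in D'}(\phi^+-\phi^-)(y)J_\ell(y-y')\phi(y').
\]
This sum does not involve $D''$, so $\phi(x)$ can be replaced by $M^\phi_{\ell,D''}(x)$. The standard deviation of the latter is at most $\Delta_{D''}(x)+\ft$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Classical equation}

In this section we use units in which the range $\ell$ of the operator is one. We assume $g\asymp1$ and $|\mu|\leq a_\ell/4$.

\begin{dfn}
For bounded $f$ let $u=U[f]$ be the bounded solution of $(A_\ell+\mu)u+gu^3=f$. Let $U_D[f]$ be the solution in $D$ that vanishes outside $D$. We set $G:=(A_\ell+\mu)^{-1}$ and $\cR:=(A_\ell+\mu+3gu^2)^{-1}$.
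\end{dfn}

\begin{lem}\label{lem:classical}
The solution exists and is unique, and the following is true.
\begin{enumerate}
\item[(A)] $|U[f]-U[f']|\leq G|f-f'|$ and $0\leq\cR\leq G$ as kernels. Moreover, $\int e^{c|x|}G(x)\,\rd x\lesssim1$.
\item[(B)] Every derivative of $U$ in $(f,\mu)$ of positive order is bounded on $L^\infty$, uniformly in $f$.
\item[(C)] $\|U[H+f]-U[H]\|_6^3\lesssim\|f\|_2$ for constant $H$.
\item[(D)] For a test function $\varphi$ we have $\|u\|_2+\|u\|_6+\|\cR\varphi\|_{H^{\sigma+1/10}}\lesssim(1+\|f\|_2)^C$.
\end{enumerate}
Parts (A) and (B) also hold for $U_D$. They hold for time-dependent functions, with suprema over time, if a part $I$ of $J_\ell$ is replaced by $\cI$.
\end{lem}
\begin{proof}
Write the equation as $(|J_\infty|+\mu)u+gu^3=f+J_\ell u$. Inverting the left side gives a monotone contraction of $L^\infty$. This yields existence, uniqueness and, with~\eqref{eq:symbol}, Part (A).

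Since $\cR^{-1}1\gtrsim1+u^2$ and $\cR\geq0$, we have $\cR(1+u^2)\lesssim1$. Each derivative of $u$ equals $\cR$ applied to a polynomial in the directions and lower derivatives that is at most linear in $u$ itself. Part (B) follows by induction. These arguments use only the positivity and the exponential moments of $J_\ell$, so they apply to both variants.

For (C), pair the equation for $v=U[H+f]-U[H]$ with $v^3$. Use $\la v^3,(A_\ell+\mu)v\ra\geq0$ and $((s+v)^3-s^3)v^3\geq v^6/4$.

For (D), let $w=\cR\varphi$. Parts (A), (C) and the equations for $u$ and $w$ bound $u$ in $H^\sigma\cap L^6$ and $w$ in $H^\sigma\cap L^\infty$. As $\sigma\geq1/3$, translation by $y$ changes both functions by $O(|y|^{1/3})$ in $L^2$. By interpolation it changes $u$ by $O(|y|^{1/6})$ in $L^3$ and $w$ by $O(|y|^{1/9})$ in $L^6$. So it changes $u^2w$ by $O(|y|^{1/9})$ in $L^2$, for $|y|\leq1$. Hence $(A_\ell+\mu)w=\varphi-3gu^2w$ is bounded in $H^{1/10}$, and~\eqref{eq:symbol} gives the claim.
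\end{proof}

\begin{rem}\label{rem:local_U}
Cutting $f$ off outside $B(x,s)$, or passing to $U_{B(x,s)}$, changes the solution on $B(x,s/2)$ by $O(e^{-cs}\|f\|_\infty)$. We always have $s\gtrsim\rho$ and $\|f\|_\infty\leq\eps^{-C}$. Thus the lemma can be applied with local norms of $f$, at the cost of an error $\eps^{100}$.
\end{rem}

\section{Effective noise and induction hypothesis}\label{sec:hyp}

At level $k$ we have deterministic numbers $\nu_k,\theta_k,g_k$ and a random field $Z_k$. Initially $\nu_0=0$, $\theta_0=1$, $g_0=\lambda$ and $Z_0=\xi$. The numbers are updated in Theorem~\ref{thm:contraction}. We denote by $U_k$ the classical solution map with $\ell=\ell_k$, $g=g_k$ and $\mu=\theta_k(\nu-\nu_k)$. Unless $\nu$ is specified, the argument $0$ stands for the zero field and $\nu=\nu_k$.

\begin{dfn}\label{dfn:noise}
The effective noise is $\zeta_k:=Q_{\ell/\Lambda}Z_k$. The local remainder at $x$ is
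\[
 K_x[h]:=M^0_{\ell,B(x,R)}[h]-U_{k,B(x,\rho\ell)}[h+\zeta_k].
\]
In units of level $k$, with $B=B(x,\rho\ell)$, $\varphi_x=Q_\ell(\cdot-x)$ and $\nu=\nu_k$, let
\[
 X(x):=\frac{W^0_{\ell,B}[\eps\varphi_x]-W^0_{\ell,B}[-\eps\varphi_x]}{2\eps\beta}-\la\varphi_x,U_{k,B}[\zeta_k]\ra.
\]
Let $\omega_k(x)$ be $a_\ell$ times the point of $[-\rho\bar\kappa,\rho\bar\kappa]$ closest to $X(x)$. We set $Z_{k+1}:=Z_k+\omega_k$. In lattice units we put $z_k:=\sum_x\bE Z_k(0)Z_k(x)$.
\end{dfn}

The fields $Z_k$ are stationary and odd in $\xi$. By induction, $\zeta_k(x)$ depends only on $\xi$ in $B(x,\ell)$, and $\omega_k(x)$ only on $\xi$ in $B(x,2\rho\ell)$. We use the same local functions on every large enough torus. The difference of free energies makes $\omega_k$ insensitive to changes of $\xi$ on small sets.

\begin{dfn}
In units of level $k$ let
\[
 Y(x):=\sup_h|K_x[h]|_{k,x},\qquad
 \delta_k(x,r):=\sup_h\int_{B(x,\ell)}\big(M^+_{\ell,B(x,r)}[h]-M^-_{\ell,B(x,r)}[h]\big).
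\]
The suprema are over $h$ of norm at most $\rho$ on $B(x,R)$ and on $B(x,r)$, respectively. The site $x$ is \emph{good} at level $k$ if the following conditions hold.
\begin{enumerate}
\item[(G0)] On $B(x,3R)$ we have $|\xi|\leq\Gamma$ and $|\zeta_k|\leq\sh/\eps$ in lattice units.
\item[(G1)] $Y(x)\leq\bar\kappa$.
\item[(G2)] $|\rD^nM^0_{\ell,B(x,R)}[h]|_{k,x}\leq\rho$ if $\|h\|_{k,B(x,R)}\leq\rho$.
\item[(G3)] $|M^\tau_{\ell,B(x,\rho\ell)}[h]|_{k,x}\leq H^{1/2}$ if $H\geq\rho$ and, in lattice units, $|h|\leq H\sh$, $|\tau|\leq\Gamma$, $|\nu-\nu_k|\leq\rho\sn$.
\item[(G4)] $\delta_k(x,r)\leq\exp(-(r/\ell)^{1/3})$ for $\rho\ell\leq r\leq R$.
\end{enumerate}
These conditions depend only on $\xi$ in $B(x,4R)$. On a torus, $\cG_k$ is the event that all sites are good at level $k$.
\end{dfn}

\begin{dfn}
The hypothesis $\mathrm H_k$ consists of the following statements.
\begin{enumerate}
\item[(H1)] $g_k/\eps$, $\theta_k(\lambda/\eps)^{1/3}$ and $z_k$ lie in $[1/2,2]$.
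\item[(H2)] A site fails to be good with probability at most $\Omega^{-n_1}$.
\item[(H3)] $\bP(Y(x)>\kappa y)\leq e^{-y^2}$ for $1\leq y^2\leq n_1\log\Omega$.
\item[(H4)] In units of level $k$, the standard deviation of $\la\varphi,\rD K_x[0]v\ra$ is at most $\varsigma$, for all test functions $\varphi$ at $x$ and all fields $v$ with $\|v\|_k\leq1$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:base}
$\mathrm H_0$ holds, and a site fails to be good at level $0$ with negligible probability.
\end{lem}
\begin{proof}
The spins are independent, so $\delta_0=0$. In units of level $0$ a spin has density proportional to $\exp(-(as^2/2+s^4/4-fs)/\lambda)$, where $a=a_1+\nu$ and $f=h+\xi$. Put $u=U[f]$ and $s=u+\lambda^{1/2}(a+3u^2)^{-1/2}v$. The exponent becomes $-v^2/2-\lambda^{1/2}c_3v^3-\lambda c_4v^4\leq-v^2/6$, up to a constant. The coefficients $c_3,c_4$ and all their derivatives in $(f,\nu)$ are bounded. Hence $K_x=O(\lambda)$ with all derivatives, uniformly in $f$. All claims follow, since $|\xi|\leq1$ in these units outside a negligible event.
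\end{proof}

From here to the end of Sec.~\ref{sec:flow} we assume $\mathrm H_0,\ldots,\mathrm H_k$. We work on a torus with $20R_{k+1}\leq N\leq\Omega^{C_0}$. The constant $C_0$ depends only on $d$ and is fixed in Sec.~\ref{sec:defects}. We write $N_k:=\lceil20R_{k+1}\rceil$.

\begin{lem}\label{lem:noise}
There is a field $Z^\circ$ such that the following holds in units of level $k$, for all deterministic $f$ with $\|f\|_\infty+\|f\|_2+\|\nabla f\|_2\leq1/\eps$.
\begin{enumerate}
\item[(A)] $\la f,Z_k-Z^\circ\ra$ and $\la f,\omega_k\ra$ have sub-Gaussian norm at most $\rho^C\kappa\|f\|_2$.
\item[(B)] The mixed moments of order two and four of the variables $\eps^{-1/2}\la f,Z^\circ\ra$ differ by $O(\eps)$ from those of a white noise of variance $z^\circ$. Moreover, $z_k,z_{k+1}=z^\circ+O(\Lambda^{-\sigma})$.
\item[(C)] For $1\leq y\leq1/\eps$ and $Z\in\{Z^\circ,Z_k,Z_{k+1}\}$ we have $|\la f,Z\ra|\lesssim\eps^{1/2}(\|f\|_2+\eps)\,y$ with probability at least $1-e^{-y^2}$.
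\item[(D)] Let $\cN_k$ be the event that both $\zeta=\zeta_k$ and $\zeta=\zeta_{k+1}$ satisfy, everywhere on the torus, $|\nabla^a\zeta|\leq\Lambda^{|a|}\eps^{-2/3}$ for $|a|\leq n+1$ and $\|\zeta\|_{L^2(B(x,\Lambda\ell))}\leq\rho$. Then $\bP(\cN_k^c)$ is negligible.
\end{enumerate}
\end{lem}
\begin{proof}
At a good site, (G1), (G2), (G4) and~\eqref{eq:interp} give
\begin{equation}\label{eq:omega}
 \omega_k(x)=a_\ell\la\varphi_x,K_x[0]\ra+O(\eps).
\end{equation}
By (H2), (H3) and the truncation, $\|\omega_k(x)\|_{\psi_2}\lesssim\rho\kappa$. The same holds at lower levels. Split the lattice into $O((\rho_i\ell_i)^d)$ classes, on each of which the centered variables $\omega_i(x)$ are independent. In lattice units this gives
\[
 \Big\|\sum_xf(x)\omega_i(x)\Big\|_{\psi_2}\leq\rho_i^C\Lambda_i^{-\sigma-1/20}\|f\|_{\ell^2}.
\]
Let $j$ be the largest level with $\ell_j\leq\eps^{100}\ell$, or $j=0$ if there is none. Put $Z^\circ=Z_j$ and $z^\circ=z_j$. Since $k-j\lesssim1$, Part (A) and the last claim in (B) follow.

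If $j=0$, then $Z^\circ$ is Gaussian. Otherwise $Z^\circ$ has dependence range $2\ell_j$ and satisfies the displayed bound with a constant $O(1+j)=O(1/\eps)$. Its spectral density is a trigonometric polynomial. By the Bernstein inequality for such polynomials it equals $z_j+O(\eps^{-2}(1\wedge\ell_j|p|))$. Replace $f$ by its averages over boxes with sides of order $\eps^{50}\ell$; the error in $L^2$ is $O(\eps^{49})$. Then $\eps^{-1/2}\la f,Z^\circ\ra$ becomes $\sum_ic_iS_i$, with $\sum c_i^2\leq\|f\|_2^2$ and $|c_i|\lesssim\eps^{24}$. The normalized box sums $S_i$ are independent unless the boxes touch. Their covariances are $z_j\delta_{ii'}+O(\eps^{20})$ and their sub-Gaussian norms are $O(1/\eps)$. The fourth cumulants of $\sum c_iS_i$ are therefore $O(\eps^{40})$, which gives (B). The Bernstein inequality for independent variables, applied to boundedly many classes of boxes, gives (C).

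The first bound in (D) follows from (C) with $y=1/\eps$. It implies that on $B(x,\Lambda\ell)$ the field $\zeta$ is within $\eps$ of the space of piecewise polynomials of degree less than $n$ on boxes of side $\ell/\Lambda^2$. This space has dimension at most $\Lambda^C$. Part (C) and a $1/2$-net of its unit ball bound the norm of the projection of $\zeta$ by $O(\eps^{1/2}(\Lambda^C+y))$. Take $y^2=\rho\log\Omega$.
\end{proof}

\section{Deterministic bounds for one step}\label{sec:step}

In this section $\xi\in\cG_k$ is fixed, $\ell'\in[\ell,L\ell]$ and $I=J_{\ell'}-J_\ell$. We use units of level $k$ unless stated otherwise; bounds involving $\Gamma$ refer to lattice units. We write $M=M_\ell$, $M'=M_{\ell'}$ and $\zeta=\zeta_k$. The maps $U,U'$ and the operators $G,G'$ correspond to $A_\ell,A_{\ell'}$ with the parameters of level $k$.

\begin{dfn}
Let $K[h]:=M[h]-U[h+\zeta]$. Let $Y^*(x)$ be $\eps^{10}$ plus the maximum of $Y$ over the sites of a grid of mesh $\lceil\ell/4\rceil$ in $B(x,3\rho^2L\ell)$. Let $\cH$ be the set of $h$ with $\|h\|_k\leq\rho/4$ and $|\nu-\nu_k|\leq2\rho^2\sn_{k+1}$.
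\end{dfn}

For $h\in\cH$ we have $|\mu|\ll a_{\ell'}$. We use repeatedly that $\nabla^aI(x-\cdot)$ is a linear combination of test functions at points within $O(\ell')$ of $x$, with bounded total weight.

\begin{lem}\label{lem:good}
For $\rho\ell\leq r\leq N/3$ and $\|h\|_k\leq\rho/2$ the following is true.
\begin{enumerate}
\item[(A)] $\delta_k(x,r)\leq\exp(-\frac12(r/\ell)^{1/3})+\ft^{1/2}$.
\item[(B)] $|\rD^jK[h]|_{k,x'}\lesssim\rho^jY^*(x)\lesssim\rho^j\bar\kappa$ for $j\leq n$ and $x'\in B(x,2\rho^2L\ell)$.
\item[(C)] If the field $v$ vanishes on $B(x,r)$, then $|\rD K[h]v|_{k,x}\lesssim\big(\exp(-\frac14(r/\ell)^{1/3})+\ft^{1/4}\big)\|v\|_k$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\delta(r)=\max_x\delta_k(x,r)$. Lemma~\ref{lem:shell} for concentric cubes of radii $r,2r,4r$ gives $\delta(4r)\leq\Omega^C(\delta(r)^2+\ft)$. We iterate this from $r=R$, where $(R/\ell)^{1/3}\gg\log\Omega$. By Remark~\ref{rem:envelope}, $\delta$ is decreasing up to an error $\Omega^C\ft$. Part (A) follows.

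By (G4), $M$ differs negligibly from $M^0_{\ell,B(x,R)}$ near $x$, hence also in $C^n$. Together with Remark~\ref{rem:local_U} this gives $|K-K_x|_{k,x}\leq\eps^{10}$ and $|\rD^nK|_{k,x}\lesssim\rho$. Part (B) follows from~\eqref{eq:interp} with $s=1/\rho$ and a partition of unity.

Along the line $h+sv$, the oscillation of $K$ near $x$ is bounded by Part (A) and Lemma~\ref{lem:classical}~(A). Its second derivative is bounded by Part (B). Now~\eqref{eq:interp} gives (C).
\end{proof}

In the next two lemmas $\eta$ is the field of Lemma~\ref{lem:HS}. Either $D=D^\circ=\bT$, or
\[
 D=B(x,r),\qquad D^\circ=B(x,3r/4),\qquad\rho^{1/2}L\ell\leq r\leq R_{k+1},\qquad|\tau|\leq\Gamma_{k+1}.
\]

\begin{lem}\label{lem:down}
Let $|h|\leq H$, where $\rho\leq H\leq4\Gamma/\sh$, and let $|\nu-\nu_k|\leq\rho\sn$. With thermal probability at least $1-\exp(-\Omega^c)$ we have $\|\eta\|_{k,D^\circ}\lesssim H^{1/2}$ and $|M^\tau_{\ell,D}[h+\eta]|_{k,y}\lesssim H^{1/2}$ for all $y\in D^\circ$.
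\end{lem}
\begin{proof}
Outside an event of the stated probability, $\|\vartheta\|_k\leq1$ and, by Lemma~\ref{lem:crude}, $|\phi|\leq2\Gamma\ell^\sigma$ in lattice units. Then $|\eta|\lesssim\Gamma$ in lattice units, and $|h+\eta|\leq H_0:=\Omega^C$ in units of level $k$.

Suppose that $|h+\eta|\leq H_i$ on $B(y,\rho\ell)$, with $H_i\geq\rho$, and let $\varphi$ be a test function at $y$. By convexity, (G3) and Remark~\ref{rem:envelope},
\[
 \log\sE\big(e^{\beta\la\varphi,\phi\ra}\,\big|\,\eta\big)\leq\beta\la\varphi,M^\tau_{\ell,D}[h+\eta+\varphi]\ra\leq2\beta H_i^{1/2}.
\]
So $|\la\varphi,\phi\ra|\leq3H_i^{1/2}$ with conditional probability at least $1-2e^{-\beta}$. Apply this to the polynomially many test functions that make up $\nabla^aI$. We obtain $\|\eta\|_k\lesssim H_i^{1/2}$, and thus $|h+\eta|\leq H_{i+1}:=H+O(H_i^{1/2})$, on a region smaller by $O(L\ell)$. After $O(\log\log\Omega)\ll\rho^{1/2}$ steps we have $H_i\leq2H$.
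\end{proof}

Let $\tilde\vartheta(s):=\vartheta(s)$ if $\|\vartheta(s)\|_k\leq\beta^{-0.49}$, and $\tilde\vartheta(s):=0$ otherwise. This process is stationary and centered. At a fixed time it equals $\vartheta$ with probability at least $1-\exp(-\Omega^c)$.

\begin{lem}\label{lem:coupling}
For $h\in\cH$ the equation $\tilde\eta=\cI M[h+\tilde\eta]+\tilde\vartheta$ has a unique solution with $\sup_s\|\tilde\eta(s)\|_k\leq\rho^{2/3}$. It depends smoothly on $h$, and the following is true.
\begin{enumerate}
\item[(A)] If $D=\bT$, then $\sE\|\eta-\tilde\eta\|_k\leq\exp(-\Omega^c)$.
\item[(B)] If $D=B(x,r)$ and $y\in B(x,r/4)$, then
\[
 |M^\tau_{\ell',D}[h]-M'[h]|_{k,y}\leq\exp\big(-\rho^{1/5}(r/L\ell)^{1/3}\big).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Write $[e](y):=\|e\|_{k,B(y,n\ell)}$. Let two arguments of norm at most $\rho/2$ differ by a field $e$, and let $e'$ be the difference of the corresponding values of $IM$. Lemma~\ref{lem:classical}~(A) and Lemma~\ref{lem:good} give
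\begin{equation}\label{eq:lipschitz}
 |e'|\leq IG|e|+T[e],\qquad[e']\lesssim\Pi G|e|+T[e].
\end{equation}
Here $\Pi$ is a probability kernel of range $O(\ell')$. The kernel $T\geq0$ has mass at most $\rho^C\bar\kappa$. It is the convolution of $\Pi$ with a kernel that decays as in Lemma~\ref{lem:good}~(C). The mass of $IG$ equals $1-(a_{\ell'}+\mu)/(a_\ell+\mu)\leq1-cL^{-\sigma}$.

By (G3), the right side of the equation maps the stated ball into itself. By~\eqref{eq:lipschitz} it is a contraction for the norm $\|\cdot\|_\infty+\bar\kappa^{1/2}\|\cdot\|_k$. This gives existence and uniqueness, and smoothness follows from the implicit function theorem.

We turn to (B). Put $e=\eta-\tilde\eta$; its law does not depend on time. Let $\varpi$ be a smooth cutoff equal to one on $B(x,5r/8)$ and supported in $D^\circ$. On the event of Lemma~\ref{lem:down}, at the sites of $B(x,9r/16)$,
\begin{equation}\label{eq:replace}
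 M^\tau_{\ell,D}[h+\eta]=M[h+\tilde\eta+\varpi e]+O\big(\delta(r/16)+\ft^{1/2}\big),
\end{equation}
by Remark~\ref{rem:envelope}. Define
\[
 \gamma:=\rho^{1/4}(r/L\ell)^{1/3}/r,\qquad\Theta(y):=e^{-\gamma r/2}\sum_{i=1}^d\cosh(\gamma(y_i-x_i)).
\]
We have $\gamma\ell'\leq\rho^{-1/12}$, and $\gamma s\leq\frac1{10}(s/\ell)^{1/3}$ for $s\leq2r$. By~\eqref{eq:symbol}, $IG\Theta\leq(1-cL^{-\sigma})\Theta$ and $\Pi G\Theta\lesssim\Theta$. Moreover, $T(1_D\Theta)\leq\rho^C\bar\kappa\Theta$ on $D$. The error in~\eqref{eq:replace} and the contributions of the exceptional thermal events are smaller than $\Theta$.

Let $X$ and $X'$ be the suprema of $\sE|e|/\Theta$ and $\sE[e]/\Theta$ over $D^\circ$. Outside $B(x,r/2)$ both ratios are at most $\rho$, by Lemma~\ref{lem:down}. Inside this cube we subtract the two equations, take expectations and use~\eqref{eq:lipschitz}. This gives
\[
 X\leq(1-cL^{-\sigma})X+\rho^C\bar\kappa X'+\rho,\qquad X'\lesssim X+\rho^C\bar\kappa X'+\rho.
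\]
Hence $X,X'\leq L^C$. By~\eqref{eq:replace}, $M^\tau_{\ell',D}[h]=\sE M^\tau_{\ell,D}[h+\eta]$ differs from $\sE M[h+\tilde\eta]$ by at most $L^Ce^{-\gamma r/6}$ on $B(x,r/4)$.

On the torus the same argument applies with $\varpi=1$ and constant $\Theta$. The only errors come from the exceptional thermal events. This proves (A) and shows that $M'[h]=\sE M[h+\tilde\eta]+O(\exp(-\Omega^c))$. Part (B) follows.
\end{proof}

\begin{lem}\label{lem:step}
For $h\in\cH$ put $u_0:=U'[h+\zeta]$, $\eta_0:=Iu_0$ and $\cR:=(A_{\ell'}+\mu+3gu_0^2)^{-1}$. Let $1\leq j\leq n$.
\begin{enumerate}
\item[(A)] $|\rD^jM'|_{k,x}\lesssim L^{Cj}$. If $\ell'=L\ell$ and the directions have unit norm at level $k+1$, then $|\rD^jM'|_{k+1,x}\lesssim1$ and $\|\rD^j(h+\tilde\eta)\|_k\lesssim L^{-\sigma/2}$.
\item[(B)] $\|\eta_0\|_k\leq2\rho^{2/3}$. In the norm $|\cdot|_{k,x}$, together with six derivatives in $h$,
\[
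 M'[h]=u_0+(1+\cR I)K[h+\eta_0]+O\big(L^C(Y^*(x)+\beta^{-0.49})^2\big).
\]
\item[(C)] If $\xi\in\cN_k$, then (G3) holds at level $k+1$ with $H^{1/2}/4$ in place of $H^{1/2}$, for all $\nu$ allowed in $\cH$.
\end{enumerate}
\end{lem}
\begin{proof}
By Remark~\ref{rem:envelope} and the implicit function theorem, the derivatives of $\tilde\eta$ up to order $n+1$ are bounded by powers of $\Omega$. So $M'[h]-\sE M[h+\tilde\eta]$ is negligible in $C^n$. Let $\cU$ be the classical solution map for the operator $A_\ell-\cI$ on time-dependent functions. It agrees with $U'$ on functions constant in time. Put $u=U[h+\tilde\eta+\zeta]$. The equation for $\tilde\eta$ is equivalent to
\begin{equation}\label{eq:F}
 F=\cI K[h+\tilde\eta]+\tilde\vartheta,\qquad u=\cU[h+\zeta+F],\qquad\tilde\eta=\cI u+F,
\end{equation}
and $M[h+\tilde\eta]=u+K[h+\tilde\eta]$.

Let $\ell'=L\ell$. We claim that $\|\rD^jF\|_k\leq L^{-10}$. If this holds up to some order, then by Lemma~\ref{lem:classical}~(B) the derivatives of $u$ up to that order are bounded in units of level $k+1$. The derivatives of $h+\tilde\eta$ then have norm $O(L^{-\sigma/2})$ at level $k$. The chain rule and Lemma~\ref{lem:good}~(B) give, for the next order,
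\[
 \|\rD^jF\|_k\lesssim L^C\bar\kappa\,\|\rD^jF\|_k+\bar\kappa\max_{1\leq i\leq j}(\rho L^{-\sigma/2})^i.
\]
This proves the claim and the second statement in (A). For the first statement repeat the argument with directions of norm $L^{-10}$ at level $k$.

By~\eqref{eq:F}, both $F$ and $\tilde\eta-\eta_0$ are $O(L^C(Y^*(x)+\beta^{-0.49}))$ on $B(x,\rho^2L\ell)$, and they are small everywhere. Replacing $K[h+\tilde\eta]$ by $K[h+\eta_0]$ thus produces the stated second-order error; distant sites are handled by Lemma~\ref{lem:good}~(C). Expand $\cU$ to first order in $F$ and use $\sE\tilde\vartheta=0$. This gives (B). The derivatives are estimated with~\eqref{eq:interp}, taking $s=L^{-C}$.

For (C), let $|h|\leq H$ in units of level $k+1$. If $H\sh_{k+1}\geq\Gamma$, Lemma~\ref{lem:crude} gives the bound $O(H^{1/3})$. If $\rho\sh/4\leq H\sh_{k+1}\leq\Gamma$, Lemma~\ref{lem:down} gives $O(L^{-\sigma/4}H^{1/2})$. In the remaining case the magnetization lies between those for the constant fields $\pm H$ and the boundary values $\pm\Gamma_{k+1}$. By (B) and Lemma~\ref{lem:coupling}~(B), these equal $U'[\pm H+\zeta]+O(1)$ when tested near $x$. By Lemma~\ref{lem:classical}~(C) they are $O(H^{1/3}+\rho^{1/3})$.
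\end{proof}

\section{Probabilistic analysis of the remainder}

\begin{dfn}
Let $\varpi_x$ be a smooth cutoff, even about $x$, equal to one on $B(x,\rho\ell)$ and supported in $B(x,2\rho\ell)$. For $\|h\|_k\leq\rho^{3/4}$ let $\check K_x[h]$ be the conditional expectation of $K_x[\varpi_xh]$, given that $x$ is good and given $\xi$ in $B(x,2\rho\ell)$. It is set to zero where the conditional probability of goodness vanishes. We put
\[
 \check K[h]:=\sum_xQ_\ell(\cdot-x)\,\check K_x[h],\qquad\bar K[h]:=\bE\check K[h].
\]
\end{dfn}

\begin{rem}\label{rem:check}
By (G4), on $\cG_k$ the functions $\check K$ and $K$ differ by $O(\eps^9)$ in $|\cdot|_{k,x}$, together with their first derivatives. By (H2), (H3) and~\eqref{eq:interp}, the supremum over $h$ of $|\rD^j\check K_x[h]|_{k,x}$ has sub-Gaussian norm $O(\rho^j\kappa)$. The functional $\bar K$ is odd in the field and commutes with translations and with $x\mapsto-x$.
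\end{rem}

\begin{thm}\label{thm:contraction}
There exist $\nu_{k+1},\theta_{k+1},g_{k+1}$, independent of $N$, with
\begin{equation}\label{eq:update}
 |\nu_{k+1}-\nu_k|/\sn+|\theta_{k+1}/\theta_k-1|+|g_{k+1}/g_k-1|\leq\rho^C\kappa,
\end{equation}
such that for $1\leq y^2\leq\rho\log\Omega$,
\[
 \bP\Big(\cG_k\cap\cN_k,\ \sup_{\|h\|_{k+1}\leq\rho^2}\big|M_{\ell_{k+1}}[h]-U_{k+1}[h+\zeta_{k+1}]\big|_{k+1,x}>L^{-1/7}\kappa y\Big)\leq e^{-y^2}.
\]
\end{thm}
\begin{proof}
Take $x=0$ and $\ell'=L\ell$, and use units of level $k+1$. Let $B=B(0,\rho^2)$. Write $Q^\circ$ and $Q'$ for the kernels in the definitions of $\zeta=\zeta_k$ and $\zeta'=\zeta_{k+1}$, and put $\zeta''=\zeta+Q'\omega_k$. Let $\cE$ be the part of $\cG_k\cap\cN_k$ on which
\[
 Y^*(0)\leq\rho\kappa y,\qquad\sup_B\,(|\zeta|+|\zeta'|)\leq\Lambda^C\eps^{1/2}y.
\]
The rest of $\cG_k\cap\cN_k$ has probability at most $e^{-y^2}/2$. This follows from (H3) and from Lemma~\ref{lem:noise}~(C), applied on a grid of mesh $\eps^{10}$. On $\cE$ we have $|\omega_k|\leq L^C\kappa y$ in $B$.

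\emph{Decomposition.} For a test function $\varphi$ put $w=\cR\varphi$ and $\tilde w=\varphi+Iw$. We have $|w(x)|\lesssim e^{-c|x|}$ and $\|u_0\|_{L^2(B)}\leq\rho^C$. Up to an error $\eps^{50}$ in $L^2$, the function $w$ has norm at most $\rho^C$ in $H^{\sigma+1/10}$. Consequently,
\begin{equation}\label{eq:w}
 \|(1-Q^\circ)w\|_2+\|(1-Q')w\|_2\leq\rho^C\Lambda^{-\sigma-1/10}.
\end{equation}
By~\eqref{eq:omega},~\eqref{eq:w} and Lemma~\ref{lem:classical}~(B),
\[
 \la a_\ell Q_\ell w,\check K[0]\ra=\la w,Q'\omega_k\ra+O(\kappa y/L)=\la\varphi,U'[h+\zeta'']-u_0\ra+O(\kappa y/L).
\]
Together with Lemma~\ref{lem:step}~(B), this shows that $\la\varphi,M'[h]-U_{k+1}[h+\zeta']\ra$ equals $T_1+T_2+T_3+T_4+O(\kappa y/L)$, where
\begin{align*}
 T_1&=\la\tilde w,\check K[h+\eta_0]-\bar K[h+\eta_0]-\check K[0]\ra,\\
 T_2&=\la\tilde w-a_\ell Q_\ell w,\check K[0]\ra,\\
 T_3&=\la\varphi,U'[h+\zeta'']-U'[h+\zeta']\ra=\la(Q^\circ-Q')\bar w,Z_k\ra,\\
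 T_4&=\la\tilde w,\bar K[h+\eta_0]\ra+\la\varphi,U'[h+\zeta']-U_{k+1}[h+\zeta']\ra.
\end{align*}
Here $\bar w$ is the average of $\cR\varphi$ over the noises on the segment from $\zeta'$ to $\zeta''$. It also satisfies~\eqref{eq:w}.

\emph{Fluctuating terms with frozen coefficients.} The functions $w,\tilde w,\bar w,\eta_0$ are determined by the list $\pi=(\varphi,h,\zeta,\zeta',\zeta'')$. We first fix a deterministic list that occurs somewhere on $\cE$. Let $[v]_x$ be the maximum of $L^{-|a|}|\nabla^av|$, $|a|\leq n$, over $B(x,n/L)$. The field $\check K$ has dependence range $O(\rho/L)$ and size $L^{\sigma/2}\kappa$. Since $\sigma/2-d/2=-\sigma$, Remark~\ref{rem:check} gives
\begin{align*}
 \|T_1\|_{\psi_2}^2&\leq\rho^C\kappa^2L^{-2\sigma}\int[\tilde w]_x^2\,\|h+\eta_0\|^2_{k,B(x,2\rho/L)}\,\rd x,\\
 \|T_2\|_{\psi_2}^2&\leq\rho^C\kappa^2L^{-2\sigma}\int[\tilde w-a_\ell Q_\ell w]_x^2\,\rd x.
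\end{align*}
We have $[\tilde w]_x\lesssim L^\sigma e^{-c|x|}$. The local norm of $h+\eta_0$ is at most $\rho^CL^{-\sigma/2}$ times an average of $1+|u_0|$ near $x$. So $\|T_1\|_{\psi_2}\leq\rho^C\kappa L^{-\sigma/2}$.

The symbol of $I-a_\ell Q_\ell$ is $O((1+|p|)^\sigma(1+|p|/L)^{-j})$ for every $j$. By the Sobolev inequality on boxes of side $1/L$, the second integral is at most $\rho^C$. So $\|T_2\|_{\psi_2}\leq\rho^C\kappa L^{-\sigma}$.

By~\eqref{eq:w} and Lemma~\ref{lem:noise}~(C), the term $T_3$ has Gaussian tails on the scale $\rho^C\eps^{1/2}\Lambda^{-\sigma-1/10}\leq\kappa/L$, up to $1/\eps$ times this scale.

\emph{Uniformity in the coefficients.} Measure the distance between two lists on $B$, using $[\,\cdot\,]$ for $\varphi$ and $h$, the unit $\sn_{k+1}$ for $\nu$, and the supremum norm for the noises. On $\cE$, moving $\pi$ by $\eps^{1/5}$ changes $T_1,T_2,T_3$ by at most $\Lambda^C\eps^{7/10}y\leq\kappa y/L$.

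The lists that occur on $\cE$ contain an $\eps^{1/5}$-net with at most $\exp(\rho^Cy^2)$ elements. Indeed, $\varphi$ and $h$ are within $\eps^2$ of piecewise polynomials on boxes of side $1/\rho$. By~\eqref{eq:interp}, closeness of these functions in the supremum norm implies closeness in $[\,\cdot\,]$. If $y\leq\eps^{-1/4}$, the noises are much smaller than $\eps^{1/5}$ on $B$ and need no net. If $y>\eps^{-1/4}$, the polynomial approximation in the proof of Lemma~\ref{lem:noise}~(D) gives a net for them with at most $\exp(\Lambda^C)\leq\exp(y^2)$ elements.

A union bound now gives $|T_1|+|T_2|+|T_3|\leq\rho^CL^{-1/6}\kappa y$ on $\cE$, for all $\varphi$ and $h$, outside an event of probability $e^{-y^2}/2$.

\emph{The mean.} In units of level $k$, for a constant $u$ and $s=(\nu-\nu_k)/\sn$, let
\[
 V(u,s):=(a+3gu^2)\,\bar K[au+gu^3],\qquad a=a_\ell+\mu.
\]
This function is odd in $u$, and its derivatives up to order five are at most $\rho^C\kappa$. Let $-(c_0+c_1s)u-c_2u^3$ be the corresponding terms of its Taylor series. Define the new parameters by
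\[
 \theta_{k+1}(\nu-\nu_{k+1})=\mu+c_0+c_1s,\qquad g_{k+1}=g+c_2.
\]
Then~\eqref{eq:update} holds. By Lemma~\ref{lem:classical}~(D), both terms of $T_4$ are at most $L^C\kappa$. This suffices if $y>\eps^{-1/4}$. Otherwise we may set the noises to zero, at a cost $L^C\kappa\eps^{1/5}$.

Without noise, differentiating the equations for $u_0$ and $w$ shows that each derivative costs at most a factor $\rho^C$. So in units of level $k$ each derivative gains a factor $\rho^C/L$, while $|u_0|\leq\rho^CL^{-\sigma/2}$, $|s|\leq\rho^CL^{-\sigma}$ and $\|w\|_1\lesssim L^\sigma$. We have
\[
 h+\eta_0=(A_\ell+\mu)u_0+gu_0^3,\qquad\tilde w=(A_\ell+\mu+3gu_0^2)w.
\]
The kernels are even. Hence we can replace $h+\eta_0$ by $v=au_0+gu_0^3$ and $\tilde w$ by $Q_\ell((a+3gu_0^2)w)$, with a relative error $\rho^CL^{-2}$ in the local $C^n$ norms. The two highest derivatives of each of these functions are smaller than this error on their own.

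The value $(Q_\ell\bar K[v])(x)$ depends on $v$ within distance $3\rho\ell$ of $x$. Expand $v$ around $x$. The term linear in $\nabla v(x)$ vanishes at $v(x)=0$ by the reflection symmetry, and its coefficient is even in $v(x)$. Therefore $(Q_\ell\bar K[v])(x)$ equals $\bar K$ evaluated at the constant $v(x)$, up to $\rho^C\kappa(L^{-\sigma/2-2}+L^{-3\sigma/2-1})$. The Taylor remainder of $V$ is at most $\rho^C\kappa L^{-5\sigma/2}$.

Pairing with $w$ and returning to units of level $k+1$ multiplies these errors by $L^{3\sigma/2}$. The main term $-\la w,(c_0+c_1s)u_0+c_2u_0^3\ra$ cancels the second term of $T_4$, up to $L^C\kappa^2$. Hence
\[
 |T_4|\leq\rho^C\kappa\,(L^{\sigma-2}+L^{-1}+L^{-\sigma})\leq\rho^CL^{-1/3}\kappa.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:next}
A field of norm at most $\rho$ on a cube can be cut off outside the concentric cube of half the radius. It then becomes a field on the torus of norm $O(\rho)$. Hence Lemma~\ref{lem:coupling}~(B) and the inequality $M^+\geq M^-$ give, on $\cG_k$,
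\begin{equation}\label{eq:better}
 \delta_{k+1}(x,r)\leq\exp\big(-\rho^{1/6}(r/\ell_{k+1})^{1/3}\big),\qquad\rho^{2/3}\ell_{k+1}\leq r\leq R_{k+1}.
\end{equation}
Once (G4) is known, bounds for the magnetization on the torus transfer to $M^0_{\ell_{k+1},B(x,R_{k+1})}$, with an error negligible in $C^n$. Lemma~\ref{lem:step} and Theorem~\ref{thm:contraction} with $y^2=\rho\log\Omega$ thus show that $\bP(\cG_k\setminus\cG_{k+1})$ is negligible.
\end{rem}

\begin{lem}\label{lem:response}
Let $N=N_k$, $\ell'\in[\ell,L\ell]$, $|\nu-\nu_k|\leq L\kappa\sn$ and $\Psi:=G'Q_{\ell/\Lambda}Z^\circ$. For a test function $\varphi$ and a field $v$ of unit norm at level $k$, the standard deviation of
\[
 \big\la\varphi,\rD M'[0]v+3gG'(\Psi^2G'v)\big\ra
\]
is at most $L^C\varsigma$. Moreover, (H4) holds at level $k+1$.
\end{lem}
\begin{proof}
We estimate errors in $L^2(\bP)$. The complement of $\cG_k$ contributes at most $\Omega^{C-n_1/4}$. Near $\varphi$, Lemma~\ref{lem:noise} gives
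\[
 \sup|\Psi|=O(\upsilon),\qquad\sup|u_0-\Psi|=O(L^C\upsilon\Lambda^{-\sigma-1/20}),\qquad\upsilon:=L^C\eps^{1/2}\Lambda^{\sigma/2}.
\]
The supremum bounds hold outside an event of probability $\eps^{100}$. We used that the kernel $G'Q_{\ell/\Lambda}$ has $L^2$ norm at most $L^C\Lambda^{\sigma/2}$. Differentiate the expansion in Lemma~\ref{lem:step}~(B). Since $\eta_0$, $\cR-G'$ and $\rD\cR\,v$ are $O(L^C\upsilon)$, we obtain
\begin{multline*}
 \rD M'[0]v=G'v-3gG'(\Psi^2G'v)+(1+G'I)\,\rD\check K[0]\,(1+IG')v\\
 +O\big(L^C(\eps\Lambda^{-1/20}+\beta^{-0.98})\big).
\end{multline*}
In the third term $\nu$ can be replaced by $\nu_k$ within the same error. The first claim now follows from (H4).

Let $\ell'=L\ell$ and $\nu=\nu_{k+1}$, and normalize $\varphi$ and $v$ at level $k+1$. As for $T_1$, finite-range dependence and (H4) bound the standard deviation of the third term by $\rho^CL^{-\sigma/2}\varsigma$. Up to a constant and the same error, $\rD U_{k+1}[\zeta_{k+1}]v$ equals $-3gG'(\Psi'^2G'v)$ with $\Psi'=G'Q'Z^\circ$. The function $f=G'\varphi\cdot G'v$ is bounded in $L^1\cap L^2$. The Wick formula and Lemma~\ref{lem:noise}~(B) give
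\[
 \mathrm{Var}\la f,\Psi^2-\Psi'^2\ra\lesssim\eps^2\,\|\hat G'\|_4^2\,\|\hat G'(\hat Q^\circ-\hat Q')\|_4^2+L^C\eps^3\lesssim\eps^2\Lambda^{-\sigma/2}.
\]
The sum of all these standard deviations is at most $\varsigma_{k+1}/2$. We pass to the local remainder as in Remark~\ref{rem:next}.
\end{proof}

\section{Removal of rare regions}\label{sec:defects}

Remark~\ref{rem:next} does not imply (H2) at level $k+1$, because $\bP(\cG_k^c)$ is too large. We now show that a bounded number of bad regions of a much lower level do no harm.

Put $k'=k+1$ and $N=N_k$. In this section $\ell,\beta,\Omega$ and the units refer to level $k'$. Let $C_1$ be a large constant depending only on $d$. Set $C_0=3C_1^2$ and $n_0=5C_1^2$. The exponents that determine $C_1$ below do not depend on $C_0$. If $\Omega\geq\lambda^{-C_1^2}$, let $j$ and $i_0$ be the largest levels with $\Omega_j\leq\Omega^{1/C_1^2}$ and $\Omega_{i_0}\leq\Omega^{1/C_1}$.

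\begin{lem}\label{lem:defect}
Let $\Omega\geq\lambda^{-C_1^2}$ and $\xi\in\cG_j\cap\ldots\cap\cG_k\cap\cN_k$. Let $\xi^*$ satisfy $|\xi^*|\leq\Gamma_j$ and agree with $\xi$ outside a union $S$ of at most $n_0$ cubes of radius $4R_j$. Objects built from $\xi^*$ are marked with a star. Then $\xi^*$ satisfies (G2)--(G4) at level $k'$. Moreover,
\[
 \|\zeta^*_{k'}-\zeta_{k'}\|_1\leq\eps^{10},\qquad|M^*_\ell[h]-M_\ell[h]|_{k',x}\leq\eps^{10}\quad\text{for }\|h\|_{k'}\leq\rho^2/2.
\]
\end{lem}
\begin{proof}
Let $\sQ=\Omega_j^C$ bound $|S|$, $1/\eps$ and $10\,\Gamma_{k'}\sum|\xi^*-\xi|$. By Lemma~\ref{lem:crude}, $|W^*-W|\leq\sQ$ at every level and in every domain, provided that $h$ and $\tau$ are $O(\Gamma_{k'})$. For large $C_1$ the number $\sQ$ is a small power of $\Omega_{i_0}$. Convexity gives, for a test function $\varphi$ and $0<s\leq1$,
\begin{equation}\label{eq:convex}
 \la\varphi,M^*[h]\ra\leq\frac{W^*[h+s\varphi]-W^*[h]}{s\beta}\leq\la\varphi,M[h+s\varphi]\ra+\frac{2\sQ}{s\beta}.
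\end{equation}

\emph{Condition (G3).} This follows from~\eqref{eq:convex} with $s=1$ and Lemma~\ref{lem:step}~(C). For fields larger than $\Gamma_{k'}$ use Lemma~\ref{lem:crude} instead.

\emph{Condition (G4).} Take $s=\beta^{-1/2}$ in~\eqref{eq:convex}. With Lemma~\ref{lem:coupling}~(B) and Lemma~\ref{lem:step}~(A) we see that $\delta^*_{k'}(x,r)$ is at most $\beta^{-1/3}$ plus the right side of~\eqref{eq:better}. This proves (G4) if $\exp(-(r/\ell)^{1/3})\geq\beta^{-1/4}$.

Otherwise $(r/\ell)^{1/3}\gtrsim\log\Omega$. Choose a cube $D'$ centered at $x$ whose shell $\Sigma$ is farther than $r/(100n_0)$ from $x$, from $S$ and from the boundary of $B(x,r)$. Around the sites of $\Sigma$ the two noises agree. Lemma~\ref{lem:shell} and~\eqref{eq:better} give $\delta^*_{k'}(x,r)\leq\Omega^C\exp(-\rho^{1/7}(r/\ell)^{1/3})$, which again implies (G4).

\emph{The noise.} Let $c_i=\|Z_i^*-Z_i\|_1$ in units of level $i$. By Def.~\ref{dfn:noise} and Lemma~\ref{lem:classical}~(A), $\|\omega_i^*-\omega_i\|_1\lesssim c_i+\sQ^C\ell_i^{-\sigma}$. The change of units gives
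\[
 c_{i+1}\lesssim L_i^{-3\sigma/2}(c_i+\sQ^C\ell_i^{-\sigma}).
\]
Hence $c_i\leq\sQ^C\ell_i^{-\sigma}$ for all $i\leq k'$, and $c_{k'}\leq\eps^{10}$.

\emph{The magnetization.} Let $\Xi_i=W^*_{\ell_i}-W_{\ell_i}$ on the torus. Let $b_i\geq1$ be the smallest number such that $|\rD^l\Xi_i[h]|\leq b_i^l$ for $1\leq l\leq n$ and $\|h\|_i\leq\rho_i$. For $i>i_0$ we enlarge this ball to radius $\rho_{i-1}^2$.

We first show that $b_{i_0}\leq\Omega_{i_0}^C$. Let $D'$ and $D$ be the neighbourhoods of $S$ of radii $2R_{i_0}$ and $4R_{i_0}$. By (G4) at level $i_0$ and Lemma~\ref{lem:shell}, $\Delta_D$ is negligible on $S$ for every noise on the segment from $\xi$ to $\xi^*$. Integrate the magnetization against $\xi^*-\xi$ along this segment. We find that $\Xi_{i_0}$ differs negligibly from the analogous quantity in $D$, hence also in $C^n$. As $|D|\leq\Omega_{i_0}^{2d}$, Remark~\ref{rem:envelope} gives the bound.

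By Lemma~\ref{lem:HS}, $\exp\Xi_{i+1}[h]=\sE\exp\Xi_i[h+\eta]$, where $\eta$ is built from $\xi$. This expectation is at least $e^{-\sQ}$, and the integrand has second moment at most $e^{2\sQ}$. Since $\sQ\ll\Omega_i^c$ for $i\geq i_0$, Lemma~\ref{lem:coupling}~(A) gives
\[
 \Xi_{i+1}[h]=\log\sE\exp\Xi_i[h+\tilde\eta],
\]
up to an error negligible in $C^n$. The law of $\tilde\vartheta$ does not depend on $h$. So the derivatives of the right side are sums of joint cumulants of derivatives of $\Xi_i[h+\tilde\eta]$. By Lemma~\ref{lem:step}~(A) and the chain rule,
\[
 b_{i+1}\lesssim1\vee L_i^{-\sigma/2}b_i.
\]
For large $C_1$ we have $(\ell_{i_0}/\ell)^{\sigma/3}b_{i_0}\leq1$, and therefore $b_{k'}\lesssim1$. The derivative of $\Xi_{k'}$ in the direction $\varphi$ is $\beta\la\varphi,M_\ell^*-M_\ell\ra$. Hence $|M_\ell^*-M_\ell|_{k',x}\lesssim1/\beta\ll\eps^{10}$.

\emph{Condition (G2).} Here we need one more derivative. Fix unit directions and put $f(s)=\rD^n\Xi_{k'}[h+s\varphi]$, so that $|f|\lesssim1$ for $|s|\leq1$. By Lemma~\ref{lem:step}~(A), the variable $\beta^{1/2}\la\varphi,\phi-M_\ell\ra$ has bounded exponential moments under the Gibbs measure of $\xi$. By the Cauchy--Schwarz inequality, its $L^p$ norms under the Gibbs measure of $\xi^*$ are $O(\sQ)$. The derivative $f^{(l)}$ is a difference of two joint cumulants. Their arguments are $l$ copies of $\beta\la\varphi,\phi\ra$ and $n$ variables with $L^p$ norms at most $\Omega^C$. Thus $|f^{(l)}|\lesssim\Omega^{Cn}(\sQ\beta^{1/2})^l$. For a large fixed $l$, the inequality~\eqref{eq:interp} gives
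\[
 |f'(0)|\lesssim\Omega^{Cn/l}\sQ\beta^{1/2}\leq\beta^{2/3}.
\]
So $\rD^n(M_\ell^*-M_\ell)=O(\beta^{-1/3})$. Condition (G2) follows from Lemma~\ref{lem:step}~(A) and Remark~\ref{rem:next}.
\end{proof}

\begin{thm}\label{thm:renewal}
Statements (H2) and (H3) hold at level $k+1$.
\end{thm}
\begin{proof}
If $\Omega<\lambda^{-C_1^2}$, then by Lemma~\ref{lem:base} and Remark~\ref{rem:next} the events $\cG_0,\ldots,\cG_{k+1}$ all fail with negligible probability. The claims follow from Theorem~\ref{thm:contraction}.

Otherwise we use the resampling procedure of Moser and Tardos~\cite{mt}; see also~\cite{hss}. Start from a sample $\xi^*$ of the noise. As long as some site is not good at level $j$, take the first such site $x$ and resample the noise in $B(x,4R_j)$. Call the final configuration $\xi$.

Fix a sequence $x_1,\ldots,x_m$ and resample along it. After each resampling the configuration has law $\bP$ and is independent of the earlier events that $x_i$ was not good. Hence the probability that the procedure starts with this sequence is at most $\Omega_j^{-n_1m}$. The probability that it also stops there, in an event $\mathcal A$, is at most $\Omega_j^{-n_1m}\bP(\mathcal A\cap\cG_j)$.

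We have $N^d\Omega_j^{-n_1}\leq\Omega_j^{-n_1/2}$. So more than $n_0$ steps are needed with probability at most $\Omega^{-2n_1}$, and $\xi\in\mathcal A$ with probability at most $2\bP(\mathcal A\cap\cG_j)$. By Remark~\ref{rem:next} and Lemma~\ref{lem:noise}~(D), outside an event of probability $2\Omega^{-2n_1}$ Lemma~\ref{lem:defect} applies and $\xi^*$ satisfies (G0). Theorem~\ref{thm:contraction}, applied to $\xi$ with $2y$ in place of $y$, gives
\[
 \bP(Y(x)>\kappa_{k+1}y)\leq2e^{-4y^2}+2\Omega^{-2n_1}
\]
at level $k+1$, for $1\leq y^2\leq n_1\log\Omega$. This implies (H3). For the largest $y$ it also gives (H2).
\end{proof}

\section{Flow equation for cumulants}\label{sec:flow}

The bound~\eqref{eq:update} is too weak to control the running parameters. We compare them with quantities that satisfy exact flow equations.

\begin{dfn}
Let $\ell'=e^t\in[\ell_k,\ell_{k+1}]$ and $N=N_k$. In lattice units let $m(H)=\bE M_{\ell'}[H](0)$ for constant $H$, and let $\chi=m'(0)$. Write the inverse function as
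\[
 H=(a_{\ell'}+\mu(t))\,m+g(t)\,m^3+O(m^5).
\]
We set $\theta(t):=\partial_\nu\mu(t)$ and, at $H=0$, $z(t):=\chi^{-2}\sum_x\bE M_{\ell'}(0)M_{\ell'}(x)$.
\end{dfn}

\begin{lem}\label{lem:flow}
Let $|\nu-\nu_k|\leq L\kappa\sn$ and $\mathfrak e:=L^C(\Lambda^{-\sigma}+\ell^{-\sigma})$. The ratios $g(t)/g_k$, $\theta(t)/\theta_k$ and $z(t)/z_k$ are $1+O(L^C\Lambda^{-\sigma})$. Moreover,
\[
 \partial_t\frac1{g(t)}=z(t)\,\sB'(t)+O(\mathfrak e),\qquad
 \partial_t\log\frac{\theta(t)^3}{g(t)}=O(\eps\mathfrak e),\qquad
 \partial_tz(t)=O(L^C\varsigma).
\]
\end{lem}
\begin{proof}
We use units of level $k$ and the notation of Sec.~\ref{sec:step}. Expansions are tested against test functions and hold in $L^4(\bP)$, unless stated otherwise. The complement of $\cG_k$ can be ignored, by (H2) and Remark~\ref{rem:envelope}. Let $|H|\leq1$ and $\bar u=U'[H]$. Lemma~\ref{lem:step}~(B) and Lemma~\ref{lem:noise} give
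\begin{equation}\label{eq:linear}
 M'[H]=\bar u+(A_{\ell'}+\mu+3g\bar u^2)^{-1}Q_{\ell/\Lambda}Z^\circ+O(L^C\kappa).
\end{equation}
This holds for all $\nu$ allowed in $\cH$, together with six derivatives in $(H,\nu)$. In particular $m=\bar u+O(L^C\kappa)$, which identifies $g(t)$ and $\theta(t)$.

By Lemma~\ref{lem:coupling}~(B), $M'$ near $x$ is a function of $\xi$ in $B(x,\rho L\ell)$, up to an error $\eps^{100}$. Using difference quotients we obtain the same for its first derivatives. The torus has volume at most $\eps^{-40}$, and $M'[0]$ is odd in $\xi$. So in all covariances below, $\bar M=\int M'$ can be replaced by a smooth restriction of the integral to $B(0,\rho^2L\ell)$. Then~\eqref{eq:linear} identifies $z(t)$.

\emph{The mean.} Let $\dot J=\partial_tJ_{e^t}$. The derivative of the free energy is given exactly by $\partial_tW=\frac\beta2\sE\la\phi,\dot J\phi\ra$. Its average over $\xi$, divided by $\beta$ and the volume, is $\frac12|\dot J|m^2+\frac12S$, where
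\[
 S:=\int\dot J(x)\Big(\mathrm{Cov}_\bP\big(M'(0),M'(x)\big)+\bE\,\mathrm{Cov}_\sP\big(\phi(0),\phi(x)\big)\Big)\rd x.
\]
Take the Legendre transform in $H$ and use $\partial_ta_{e^t}=-|\dot J|$. At $m=0$ we get
\[
 \partial_t\mu(t)=-\tfrac12\partial_m^2S,\qquad\partial_tg(t)=-\tfrac1{12}\partial_m^4S.
\]
The kernel $\dot J(x-y)$ is an integral of products $q_{\ell'}(x-v)q_{\ell'}(y-v)$, so $S$ involves only tested fields. The thermal covariance equals $\rD M'/\beta$ and contributes $O(L^C\eps\ell^{-\sigma})$. By~\eqref{eq:linear},
\[
 S=\eps z_k\int\frac{\hat{\dot J}(p)}{(\hat A_{\ell'}(p)+\mu+3gm^2)^2}\,\frac{\rd p}{(2\pi)^d}+O(\eps\mathfrak e).
\]
The difference between this integral and the sum over the dual torus is exponentially small. By Lemma~\ref{lem:step}~(A) and~\eqref{eq:interp}, the formula can be differentiated four times in $(m,\nu)$. We have $\sB'=54\int\hat{\dot J}\hat A_{\ell'}^{-4}\,\rd p/(2\pi)^d$. In lattice units we therefore obtain
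\[
 \partial_tg(t)=-g_k^2\big(z_k\sB'(t)+O(\mathfrak e)\big),\qquad
 \partial_t\theta(t)=-\tfrac13g_k\theta_k\big(z_k\sB'(t)+O(\mathfrak e)\big).
\]
This gives the first two equations.

\emph{The covariance.} Let $\psi=\partial_HM'$. Differentiating $\partial_tW$ in $H$ gives
\[
 \partial_t\bar M=|\dot J|\chi\bar M+\la\psi-\chi,\dot JM'\ra+\tfrac1{2\beta}\partial_H\mathrm{tr}(\dot J\,\rD M').
\]
Let $O$ be the density of the second term. It is a constant times an average of the products $\la q,\psi-\chi\ra\la q,M'\ra$, where $q$ now runs over translates of $q_{\ell'}$. Apply this identity to $\chi$ and to the variance of $\bar M$. The first term cancels in $z(t)$, and we find
\begin{equation}\label{eq:z}
 \eps\chi^2\partial_tz(t)=2\,\bE(\bar MO)-2\eps z(t)\chi\,\bE\,\partial_HO+O(L^C\eps^{1/2}/\beta).
\end{equation}
By~\eqref{eq:linear}, at $H=0$,
\[
 M'=\Psi+O(L^C\kappa),\quad\psi-\chi=O(L^C\kappa),\quad\partial_H\psi=-6g\chi^2G'\Psi+O(L^C\kappa).
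\]
Lemma~\ref{lem:response} gives the finer expansion
\[
 \psi-\chi=-3g\chi\,G'(\Psi^2-\bE\Psi^2)+O(L^C\varsigma)\quad\text{in }L^2(\bP).
\]
Its main term is $O(L^C\eps)$, because $4\sigma>d$. Put $P=\bE\la q,G'\Psi\ra\la q,\Psi\ra$. For each product in $O$, the Wick formula gives
\[
 \bE(\bar MO)=-6\eps z_kg\chi^3P+O(L^C\eps\varsigma),\qquad
 \bE\,\partial_HO=-6g\chi^2P+O(L^C\varsigma).
\]
The main terms cancel in~\eqref{eq:z}. This proves the third equation.
\end{proof}

\section{Uniform bounds}

\begin{thm}\label{thm:uniform}
For small $\lambda>0$ the hypothesis $\mathrm H_k$ holds for all $k$. There exist $\nu_c\in\bR$ and $z,\theta>0$ such that $|\nu_k-\nu_c|\leq\rho_k^C\kappa_k\sn_k$ and, as $k\to\infty$,
\[
 z_k\to z,\qquad g_k\sim\frac1{bz\log\ell_k},\qquad\theta_k\sim\theta\,(\log\ell_k)^{-1/3}.
\]
\end{thm}
\begin{proof}
\emph{The base case} is Lemma~\ref{lem:base}.

\emph{The inductive step.} Assume $\mathrm H_0,\ldots,\mathrm H_k$. Statements (H2)--(H4) at level $k+1$ were proved in Theorem~\ref{thm:renewal} and Lemma~\ref{lem:response}. It remains to prove (H1).

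By~\eqref{eq:update}, $|\nu_k-\nu_i|\leq\rho_i^C\kappa_i\sn_i$ for $i\leq k$. So Lemma~\ref{lem:flow} applies at the fixed value $\nu=\nu_k$ for all $t\leq\log\ell_k$. At $t=\log\ell_i$ the torus changes. On both tori the magnetization near a good site $x$ is negligibly close to $M^0_{\ell_i,B(x,R_i)}$ in $C^n$. By (H2), the relative jumps of $g(t),\theta(t),z(t)$ are therefore at most $\Omega_i^{-10}$.

As functions of $t$, both $L^C\varsigma$ and $\eps\mathfrak e$ are bounded by a constant times
\[
 (\lambda^{-1}+bt)^{-1-\alpha_1/50}+\lambda^{1/4}e^{-t/10}.
\]
The integral of this function is finite and tends to zero with $\lambda$. Hence $z(t)$ and $\lambda\theta(t)^3/g(t)$ stay close to one. Moreover, the integral of $\mathfrak e$ over $[0,t]$ is a small fraction of $\lambda^{-1}+bt$. By~\eqref{eq:bubble}, the product $g(t)(\lambda^{-1}+bt)$ stays close to one as well. Thus the three numbers in (H1) are close to one at level $k$. By~\eqref{eq:update} and Lemma~\ref{lem:noise}~(B), statement (H1) holds at level $k+1$.

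Finally, let $\nu_c=\lim\nu_k$ and integrate the flow equations at $\nu=\nu_c$. The functions $z(t)$ and $\theta(t)^3/g(t)$ have positive limits. If $z$ is the first of them, then $1/g(t)\sim bzt$.
\end{proof}

\section{Effective equation and scaling limits}\label{sec:limit}

We return to the measure~\eqref{eq:gibbs}, with $\lambda$ fixed and no upper bound on $N$. In this section $\|\cdot\|_p$ denotes the $L^p$ norm with respect to the noise and the thermal randomness together.

\begin{thm}\label{thm:effective}
Let $k$ be large, $N\geq\ell_{k+1}$, $|H|\leq\sh_k$ and $|\nu-\nu_c|\leq\sn_k$. There exist fields $u$ and $F$, stationary jointly with $\xi$ and $\phi$, such that
\begin{equation}\label{eq:effective}
 Au+\theta_k(\nu-\nu_c)u+g_ku^3=H+\zeta_k+F.
\end{equation}
In units of level $k$ they satisfy $\|F(x)\|_2+\|\la\varphi,\phi-u\ra\|_2\leq\rho^C\kappa$ and $\|\la\varphi,\phi\ra\|_2\leq\rho$ for every test function $\varphi$.
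\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:HS} with $\ell'=\infty$. Averaging the identity in the proof of Lemma~\ref{lem:crude} over $\xi$ gives $\|\phi(x)\|_p\lesssim p^{1/4}\lambda^{-1/2}$ in lattice units. Condition on $\xi$, on $\eta$ and on the spins $\tau$ outside $B=B(x,\rho\ell)$. The spins in $B$ then have law $\sP^\tau_{\ell,B}[H+\eta]$. Outside an event of probability $2\Omega^{-n_1}$, condition (G3) holds at $x$ and $|\tau|\leq\Gamma$ near $B$.

Let $V=\|H+\eta\|_{k,B(x,2\rho\ell)}$, and let $X$ be the supremum of $\|\la\varphi,\phi\ra\|_n$ over test functions. The exponential bound in the proof of Lemma~\ref{lem:down} gives $X\lesssim(\|V\|_n+\rho)^{1/2}$. Stationarity and the Sobolev inequality give $\|V\|_n\lesssim\rho^{d/n}(1+X)$. Hence $X,\|V\|_n\leq\rho^{2/3}$. In particular, $V\leq\rho^{3/4}$ outside an event of probability $\eps^{100}$.

Consider the supremum of $|M^\tau_{\ell,B}[h]-U_{k,B}[h+\zeta_k]|_{k,x}$ over $|\tau|\leq\Gamma$ and $\|h\|_{k,B(x,2\rho\ell)}\leq\rho^{4/5}$. It depends only on $\xi$ in $B(x,2\rho\ell)$, so it has the same law on $\bT$ as on $\bZ^d$. By (H2), (H3) and (G4) it is at most $\rho\kappa$ outside an event of probability $\eps^{100}$. Outside all these events, convexity bounds the logarithm of the conditional expectation of
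\[
 \exp\big(\pm\beta\kappa\la\varphi,\phi-U_{k,B}[H+\eta+\zeta_k]\ra\big)
\]
by $2\beta\rho\kappa^2$. For large $k$ we have $\beta\kappa^2\geq1$.

Put $u=U_k[H+\eta+\zeta_k]$. By Lemma~\ref{lem:classical}~(A), $\|u(x)\|_4\leq\rho$, and $u$ is exponentially close to the solution in $B$ near $x$. It follows that $\|\la\varphi,\phi-u\ra\|_2\lesssim\rho\kappa$. Finally, $A=A_\ell-I$ and $\eta=I\phi+\vartheta$. So~\eqref{eq:effective} holds with
\[
 F=I(\phi-u)+\vartheta-\theta_k(\nu_c-\nu_k)u,
\]
and $F$ satisfies the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use units of level $k$ and write $\mu=\theta_k(\nu-\nu_c)\geq0$. By Lemma~\ref{lem:noise}, $\upsilon:=\|\zeta_k(x)+F(x)\|_2\leq\eps^{0.49}$. Let $\bar u$ solve $\mu\bar u+g_k\bar u^3=H$. Multiply~\eqref{eq:effective} by $(u-\bar u)^3$ and take expectations. By stationarity the term with $A$ is non-negative, so
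\begin{equation}\label{eq:L6}
 \|u(x)-\bar u\|_6\lesssim\upsilon^{1/3}.
\end{equation}

\emph{Part (C).} Let $k$ be the largest level with $H\leq\sh_{k+1}$. For small $H$ Theorem~\ref{thm:effective} applies, and $\bar u\geq L^{-C}$. By~\eqref{eq:L6} the magnetization equals $(1+o(1))\bar u$. We have $\log\ell_k\sim\frac2d\log\frac1H$. The claim follows from Theorem~\ref{thm:uniform}.

\emph{Part (A).} Now $H=0$. Choose $k$ with $\ell_{k+1}\leq r<\ell_{k+2}$. Then Theorem~\ref{thm:effective} applies and $\mu\sim\sm(\ell/r)^\sigma$. Multiplying~\eqref{eq:effective} by $u$ shows that the mean of $uAu+\mu u^2$ is at most $\upsilon\|u\|_2$. We use $1\wedge|p|^2\lesssim\hat A(p)$ and~\eqref{eq:L6} to obtain
\begin{equation}\label{eq:increments}
 \|u(x)-u(0)\|_2\lesssim(1+|x|)\,\upsilon^{2/3},\qquad
 \|u(x)^3-u(0)^3\|_1\lesssim(1+|x|)\,\upsilon^{4/3}.
\end{equation}
If $\sm>0$, we also get $\|u\|_2\leq L^C\upsilon$, and so $\|u^3\|_1\leq L^C\upsilon^{4/3}$.

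Let $f_r$ be the rescaled function $f$, and put $w=(A+\mu)^{-1}f_r$ on $\bZ^d$. If $\sm=0$, assume for the moment that $\hat f$ has compact support that does not contain the origin. Then $w$ has integral zero and first absolute moment at most $L^C$. In both cases
\[
 \la f_r,\phi\ra=\la w,\zeta_k\ra+O\big(L^C(\kappa+\upsilon^{4/3})\big)\quad\text{in }L^1.
\]
The variable $\varPhi_r(f)$ equals $(r/\ell)^{\sigma/2}\eps^{-1/2}\la f_r,\phi\ra$, so the error tends to zero. By Lemma~\ref{lem:noise}~(A) we may replace $Z_k$ by $Z^\circ$. The main term is then a sum $\sum c_iS_i$ as in the proof of that lemma. Its cumulants of order three and higher tend to zero. Its variance tends to that of the stated limit. This proves the convergence for such $f$, and joint convergence follows by linearity.

It remains to treat general $f$ when $\sm=0$. Decompose $f$ into pieces $f^{(i)}$ with frequencies of order $2^{-i}$. The estimate just proved is uniform over bounded families of functions with frequencies in a fixed annulus. Applying it at scale $2^ir$ gives $\|\varPhi_r(f^{(i)})\|_1\lesssim2^{-|i|\sigma/2}$ for $r^{-1/2}\leq2^i\leq r^{1/2}$. The higher frequencies contribute $o(1)$, because $f$ is smooth. The lower frequencies contribute at most $r^{-\sigma/4}(\log r)^C$, by the last bound in Theorem~\ref{thm:effective} at a scale close to $r^{3/2}$. Since $2\sigma<d$, the limiting variances converge as well.

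\emph{Part (B).} Take $r=N$ and $\mu=0$ above, and let $\tilde u$ be the average of $u$ over the torus. By~\eqref{eq:increments}, the average of $u^3$ differs from $\tilde u^3$ by at most $L^C\upsilon^{4/3}$ in $L^1$. Average Eq.~\eqref{eq:effective} over the torus. We find that, in lattice units, $N^{d/2}g_k\tilde u^3$ converges in law to a centered Gaussian variable of variance $z$. In units of level $k$ the average of $\phi-u$ is $O(\rho^C\kappa)$, which is much smaller than the scale $\eps^{1/6}(\ell/N)^{d/6}$ of $\tilde u$. The claim follows from $g_k\sim1/(bz\log N)$.
\end{proof}

\end{document}
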